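\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\val}{\operatorname{val}}
\newcommand{\net}{\mathcal{N}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Open question}

\begin{document}
\title[Conjugacy of minimal subshifts and dimension]{The complexity of topological conjugacy of minimal subshifts increases with dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Borel complexity, topological conjugacy, minimal subshifts, Toeplitz subshifts, growth of groups}
\subjclass[2020]{Primary 03E15, Secondary 37B10, 37A20}

\begin{abstract} We prove that the Borel complexity of topological conjugacy of minimal $\Z^d$-subshifts strictly increases with $d$, both for pointed and for unpointed subshifts. For $d \geq 2$, conjugacy of Toeplitz $\Z^d$-subshifts is not treeable, which answers a question of Sabok and Tsankov. More generally, we show that a Borel reduction between conjugacy relations constrains the growth of the acting groups, and we obtain continuum many finitely generated amenable groups whose conjugacy relations are pairwise incomparable. Finally, we show that no measure preserving action whose square has spectral gap is Borel reducible to conjugacy of minimal $\Z$-subshifts.
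\end{abstract}
\maketitle

\section{Introduction}

Borel reducibility makes it possible to compare classification problems, and the position of topological conjugacy is now known for several large classes of zero-dimensional systems. Clemens \cite{Clemens} proved that conjugacy of subshifts is a universal countable Borel equivalence relation. Kaya \cite{Kaya} proved that conjugacy of pointed Cantor minimal systems is Borel bireducible with equality of countable sets of reals, and he ended his paper with two questions. One of them, on unpointed Cantor minimal systems, was recently settled: that relation is not Borel \cite{Deka} and is bireducible with isomorphism of countable graphs \cite{Dai}. The other, in its general form, asks for the complexity of conjugacy of pointed minimal subshifts.

Much less is known about minimal subshifts. For a countable group $G$, let $\cong_G$ denote conjugacy of minimal $G$-subshifts and let $\cong_G^*$ denote conjugacy of pointed minimal $G$-subshifts. Gao, Jackson and Seward \cite{GJS} showed that conjugacy of free minimal $G$-subshifts is not smooth when $G$ is infinite and is hyperfinite when $G$ is locally finite. They asked for its complexity in general \cite[Problem 9.4.11]{GJS}, and Gao asked whether $\cong_{\Z}$ is hyperfinite or universal \cite[Question 1.8]{Open}. Sabok and Tsankov \cite{ST} proved that conjugacy of Toeplitz $G$-subshifts is not hyperfinite when $G$ is residually finite and non-amenable. They asked whether it is hyperfinite for $\Z$, and whether it is so for every residually finite amenable group. Hyperfiniteness has been established for some classes of Toeplitz $\Z$-subshifts \cite{KayaToeplitz,GLPS}. To our knowledge, the published results do not separate the conjugacy relations of any two infinite finitely generated groups.

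Our main result is that the free abelian groups already give infinitely many different complexities.

\begin{theorem}\label{theorem-dimension} For every $d \geq 1$,
\[ {\cong_{\Z^d}}\ <_B\ {\cong_{\Z^{d+1}}} \qquad \text{and} \qquad {\cong^*_{\Z^d}}\ <_B\ {\cong^*_{\Z^{d+1}}}. \]
The same is true for the restrictions of these relations to free Toeplitz subshifts.
\end{theorem}

In particular, none of these relations is universal. The theorem is a dynamical counterpart of Thomas' theorem that the isomorphism problem for torsion-free abelian groups becomes strictly harder with the rank \cite{Thomas}. Both minimality and finiteness of the alphabet matter here: by \cite{Clemens} and \cite{Dai}, if either is dropped, then unpointed conjugacy has the largest possible complexity already for $d=1$.

The next theorem answers the second question of Sabok and Tsankov in the negative.

\begin{theorem}\label{theorem-treeable} For every $d \geq 2$, neither pointed nor unpointed conjugacy of free Toeplitz $\Z^d$-subshifts is treeable. Hence neither is hyperfinite.
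\end{theorem}

Theorem \ref{theorem-dimension} is an instance of a general principle, namely that Borel reductions see the growth of the acting group. We write $v_G(n)$ for the size of the ball of radius $n$ in a finitely generated group $G$. A \textit{weak Borel reduction} is a countable-to-one Borel map which sends equivalent points to equivalent points.

\begin{theorem}\label{theorem-growth} Let $G$ and $H$ be finitely generated groups. Suppose that pointed or unpointed conjugacy of free minimal $(G \times \Z^2)$-subshifts is weakly Borel reducible to $\cong_H$ or to $\cong_H^*$. Then there is an integer $C$ such that
\[ \lim_{n \rightarrow \infty} \frac{v_H(Cn)}{n\, v_G(n)}=\infty. \]
\end{theorem}

Together with the known supply of groups of intermediate growth, this shows that the problem of Gao, Jackson and Seward has continuum many different answers. The first pairwise incomparable countable Borel equivalence relations were found by Adams and Kechris \cite{AK} by means of cocycle superrigidity, which is not used here.

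\begin{theorem}\label{theorem-antichain} There are continuum many finitely generated amenable groups $G$ for which the relations $\cong_G$ are pairwise incomparable under Borel reducibility. The same holds for the relations $\cong_G^*$, and for the restrictions of both to free subshifts.
\end{theorem}

We do not decide whether $\cong_{\Z}$ is hyperfinite. However, the method excludes many of the usual witnesses to non-hyperfiniteness.

\begin{theorem}\label{theorem-onedimension} Let a countable group $\Gamma$ act in a Borel and measure preserving way on a non-atomic standard probability space $(\Omega,\mu)$. If the diagonal action on $\Omega \times \Omega$ has spectral gap, then the orbit equivalence relation of $\Gamma$ on $\Omega$ is not weakly Borel reducible to $\cong_{\Z}$.
\end{theorem}

This applies to $SL_2(\Z)$ acting on the torus $\mathbb{T}^2$, to Bernoulli shifts of non-amenable groups, and to all weakly mixing actions of Kazhdan groups.

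The proofs rest on the fact that a block code moves information at finite speed. If $n$ codes of radius $r$ are applied to a configuration, what happens at the origin depends only on a ball of radius $rn$. A Borel reduction need not use codes of bounded radius, so we must first discard a set of small measure. We construct actions for which this loses nothing, and in which $n$ steps bring a prescribed amount of information to finitely many coordinates. We then realize these actions by conjugacies between minimal subshifts. The final count is in the spirit of the slow entropy obstructions to smooth realization of Katok and Thouvenot \cite{KT}.

Section 2 collects the background. In Section 3, we describe the behavior of a weak Borel reduction on a large set. In Section 4, we associate a linear action to a directed graph and bound the growth of the graph in terms of the target of a reduction. In Section 5, we represent one such action by minimal $(G \times \Z^2)$-subshifts. Theorems \ref{theorem-dimension}--\ref{theorem-antichain} are proved in Section 6 and Theorem \ref{theorem-onedimension} in Section 7. Section 8 contains open questions.

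\section{Preliminaries}

\subsection{Minimal subshifts}

Let $G$ be a finitely generated group with a word length $|\cdot|$. We use the left invariant metric $|g^{-1}h|$ and write $B_n$ for the ball of radius $n$ around the identity. The group acts on $\N^G$ by $(g \cdot x)(h)=x(g^{-1}h)$. A $G$-\textit{subshift} is a non-empty compact invariant subset of $\N^G$. Such a set uses only finitely many letters, and we identify other finite alphabets with subsets of $\N$. A subshift is \textit{minimal} if all of its orbits are dense and \textit{free} if all stabilizers are trivial. Two minimal subshifts are either equal or disjoint.

A set $A \subseteq G$ is \textit{syndetic} if $AF=G$ for some finite $F$. A point $y$ of a compact $G$-space is \textit{almost periodic} if $\{g: g^{-1} \cdot y \in U\}$ is syndetic for each neighborhood $U$ of $y$. This holds exactly when the orbit closure of $y$ is minimal, so every non-empty compact $G$-space has such points. If each of these sets contains a subgroup of finite index, then $y$ is a \textit{Toeplitz point}. A \textit{Toeplitz subshift} is a subshift which is the orbit closure of a Toeplitz point.

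\begin{fact}\cite{GJS}\label{fact-free} Every countable group has a free subshift.
\end{fact}

A \textit{rule of radius} $r$ is a function $\phi: \{0,\dots,m-1\}^{B_r} \rightarrow \N$ for some $m$. It defines the \textit{block code} which sends $x$ to the configuration $g \mapsto \phi((g^{-1} \cdot x) \upharpoonright B_r)$. If $x$ and $x'$ agree on $B_{n+r}$, then their images agree on $B_n$. A \textit{conjugacy} between subshifts is an equivariant homeomorphism. By the Curtis--Hedlund--Lyndon theorem, it is the restriction of a block code. A \textit{pointed} subshift is a pair $(X,x)$ with $x \in X$, and conjugacies of pointed subshifts are required to match the distinguished points.

\subsection{The dyadic odometer}

Let $\Z_2$ be the group of $2$-adic integers and let $\val$ be the $2$-adic valuation. We say that $e \in \{0,1\}^{\Z}$ \textit{codes} $z \in \Z_2$ if $e(n) \equiv \val(z+n) \pmod 2$ whenever $z+n \neq 0$.

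\begin{lemma}\label{lemma-parity} A sequence codes at most one element of $\Z_2$. If $e$ codes $z$, the integers $n_i$ converge to $w \in \Z_2$, and $e(n_i+\cdot)$ converges to $e'$, then $e'$ codes $z+w$.
\end{lemma}
\begin{proof} If $\val(z-z')=l<\infty$, pick $n \in \Z$ with $\val(z+n)=l+1$. Then $\val(z'+n)=l$, so no sequence codes both $z$ and $z'$. The second claim holds because $\val$ is locally constant away from $0$.
\end{proof}

Consequently, the sequence coding an element of $\Z_2 \setminus \Z$ is a Toeplitz point whose orbit closure $P$ is free. This is the period doubling subshift.

\subsection{Countable Borel equivalence relations}

The minimal $G$-subshifts form a Borel subset of the space of compact subsets of $\N^G$ with the Vietoris topology. So do the free minimal subshifts and, for $G=\Z^d$, the Toeplitz subshifts \cite{GJS,ST}. As there are only countably many rules, $\cong_G$ and $\cong_G^*$ are countable Borel equivalence relations.

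We write $E \leq_B F$ if there is a Borel map $f$ such that $x \mathbin{E} y \Leftrightarrow f(x) \mathbin{F} f(y)$, and $E<_B F$ if in addition $F \nleq_B E$. A Borel reduction between countable Borel equivalence relations is a weak Borel reduction, and weak Borel reductions can be composed. A countable Borel equivalence relation is \textit{treeable} if its classes are the components of an acyclic Borel graph. Hyperfinite relations are treeable, and treeability passes to Borel subrelations and to restrictions to Borel sets \cite[Section 3]{JKL}.

\begin{fact}\cite{AS}\label{fact-kazhdan} The orbit equivalence relation of an essentially free, ergodic, probability measure preserving action of a countably infinite Kazhdan group is not treeable.
\end{fact}

\subsection{Groups of intermediate growth}

Two increasing functions are \textit{equivalent} if each is eventually bounded by the other after a linear change of variable.

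\begin{fact}\cite[Theorem A]{BE}\label{fact-growth} Let $\eta \approx 2.4675$ be the positive root of $X^3-X^2-2X-4$. If an increasing function $g$ satisfies $g(2R) \leq g(R)^2 \leq g(\eta R)$ for all large $R$, then $g$ is equivalent to the growth function of a finitely generated group.
\end{fact}

\section{Weak Borel reductions on large sets}

In this section, $\Omega$ is a compact metric space with a Borel probability measure $\mu$, and $S$ is a non-empty finite family of measure preserving Borel automorphisms of $\Omega$. Repetitions in $S$ are allowed and are counted. Let
\[ T\xi=\frac{1}{|S|}\sum_{s \in S} \xi \circ s \]
and let $\mathbb{E}$ be the conditional expectation onto the $\sigma$-algebra of sets invariant under every $s \in S$. We call $S$ \textit{expanding} if $\|T-\mathbb{E}\| \leq 1/16$ on $L^2(\Omega,\mu)$.

The following lemma is a measurable version of the pruning argument for expander graphs with faulty vertices; compare \cite{Upfal}.

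\begin{lemma}\label{lemma-core} Let $S$ be expanding and let $K \subseteq \Omega$ be Borel with $\mu(K) \geq 63/64$. Then there is a Borel set $K' \subseteq K$ with $\mu(K') \geq 1/2$ such that, for every $\omega \in K'$, at least three quarters of the $s \in S$ satisfy $s\omega \in K'$.
\end{lemma}
\begin{proof} Define an increasing sequence of Borel sets by $D_0=\Omega \setminus K$ and
\[ D_{n+1}=D_0 \cup \{\omega: T1_{D_n}(\omega)>1/4\}. \]
Let $I$ be the invariant set on which $\mathbb{E}1_{D_0} \leq 1/16$. By Markov's inequality, $\mu(I) \geq 3/4$.

We show by induction that $\mathbb{E}1_{D_n} \leq 1/8$ almost everywhere on $I$. Assume this for $n$ and let $A \subseteq I$ be invariant. At almost every point of $A$ where $T1_{D_n}>1/4$, we have $(T-\mathbb{E})1_{D_n \cap A}>1/8$. By Chebyshev's inequality, these points have measure at most
\[ \frac{8^2}{16^2}\,\mu(D_n \cap A) \leq \frac{\mu(A)}{32}. \]
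Thus $\mu(D_{n+1} \cap A) \leq \mu(A)/16+\mu(A)/32 \leq \mu(A)/8$. Since $A$ was arbitrary, the induction is complete.

Let $K'$ be the complement of $D=\bigcup_n D_n$. Then $\mu(D) \leq 1/4+1/8$. If $\omega \in K'$, then $T1_{D_n}(\omega) \leq 1/4$ for all $n$, and hence $T1_D(\omega) \leq 1/4$.
\end{proof}

Now let $H$ be a finitely generated group. Let $f$ be a countable-to-one Borel map from $\Omega$ to the minimal $H$-subshifts, or to the pointed minimal $H$-subshifts, such that $f(\omega)$ and $f(s\omega)$ are conjugate for all $\omega \in \Omega$ and $s \in S$. To treat the two cases together, put
\[ C(\omega)=X \ \text{ if } f(\omega)=X, \qquad C(\omega)=\{x\} \ \text{ if } f(\omega)=(X,x). \]
By minimality, $C(\omega) \cap C(\omega') \neq \emptyset$ implies $f(\omega)=f(\omega')$. By the Lusin--Novikov theorem \cite[18.10]{Kechris}, there is a Borel map $\iota: \Omega \rightarrow \N$ such that $\omega \mapsto (f(\omega),\iota(\omega))$ is injective. We write $\omega \approx_n \omega'$ if $\iota(\omega)=\iota(\omega')$ and some $x \in C(\omega)$ and $x' \in C(\omega')$ agree on $B_n$. These relations decrease with $n$. They need not be transitive.

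\begin{proposition}\label{proposition-uniform} Suppose that $S$ is expanding. Then there are a Borel set $K'$ with $\mu(K') \geq 1/2$ and integers $m \geq 2$, $r \geq 1$ and $n_0$ such that the following hold.
\begin{itemize}
\item[a.] For $\omega \in K'$, we have $\iota(\omega)<m$ and $C(\omega) \subseteq \{0,\dots,m-1\}^H$.
\item[b.] For every $\delta>0$ there is $n$ such that any $\omega,\omega' \in K'$ with $\omega \approx_n \omega'$ are at distance less than $\delta$.
\item[c.] If $n \geq n_0$ and $\omega,\omega' \in K'$ satisfy $\omega \approx_{n+r} \omega'$, then for at least half of the $s \in S$ we have $s\omega,s\omega' \in K'$ and $s\omega \approx_n s\omega'$.
\end{itemize}
\end{proposition}
\begin{proof} Enumerate the rules, and let $\phi_s(\omega)$ be the first rule whose block code is defined on $C(\omega)$ and maps it onto $C(s\omega)$. This is a Borel function of $\omega$ with values in a countable discrete set. By Lusin's theorem, there is a compact set $K$ with $\mu(K) \geq 63/64$ on which the maps $C$, $\iota$, $\iota \circ s$ and $\phi_s$, for $s \in S$, are all continuous. Except for $C$, they take finitely many values on $K$. Choose $m$ to exceed the values of $\iota$ and the alphabet sizes of the rules which occur, and choose $r \geq 1$ to bound the radii of these rules. Let $K' \subseteq K$ be given by Lemma \ref{lemma-core}. Then (a) holds.

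Suppose that (b) fails for some $\delta$. Then there are $\omega_n \approx_n \omega'_n$ in $K$ at distance at least $\delta$, with witnesses $x_n \in C(\omega_n)$ and $x'_n \in C(\omega'_n)$. Along a subsequence, $\omega_n \rightarrow \omega$ and $\omega'_n \rightarrow \omega'$ in $K$, while $x_n$ and $x'_n$ converge to a common limit. By continuity, this limit lies in $C(\omega) \cap C(\omega')$, and $\iota(\omega)=\iota(\omega')$. Hence $\omega=\omega'$, a contradiction.

By (b) and uniform continuity on $K$, there is $n_0$ such that, for $\omega,\omega' \in K'$, the relation $\omega \approx_{n_0} \omega'$ implies
\[ \phi_s(\omega)=\phi_s(\omega') \quad \text{and} \quad \iota(s\omega)=\iota(s\omega') \quad \text{for all } s \in S. \]
Let $n \geq n_0$ and let $x,x'$ witness $\omega \approx_{n+r} \omega'$. For each $s$, the images of $x$ and $x'$ under the common rule $\phi_s(\omega)$ witness $s\omega \approx_n s\omega'$. Finally, each of the conditions $s\omega \in K'$ and $s\omega' \in K'$ fails for at most a quarter of the $s \in S$. This proves (c).
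\end{proof}

\section{Linear actions associated with networks}

A \textit{network} is a pair $\net=(\Lambda,\mathcal{T})$ consisting of a countable set $\Lambda$ of \textit{labels} and a non-empty finite set $\mathcal{T}$ of maps from $\Lambda$ to itself. For $\Delta \subseteq \Lambda$, let $\Delta^{(n)}$ be the set of labels obtained from elements of $\Delta$ by applying at most $n$ maps from $\mathcal{T}$.

Fix a prime $p>6400$ for the rest of the paper. Each $\tau \in \mathcal{T}$ defines a continuous linear operator $t_{\tau}: a \mapsto a \circ \tau$ on $\F^{\Lambda}$. Let $\mathcal{R}$ be the unital $\F$-algebra generated by these operators. The countable group $GL_3(\mathcal{R})$ acts by continuous automorphisms on the compact group
\[ \Omega_{\net}=(\F^{\Lambda})^3=(\F^3)^{\Lambda} \]
and preserves its Haar measure $\mu$. Let $E_{\net}$ be the orbit equivalence relation.

For $i \in \Z/3\Z$ and $\ell \in \F^{\mathcal{T}}$, let $u_i(\ell)$ be the elementary matrix which replaces the component $\omega_i$ of $\omega=(\omega_1,\omega_2,\omega_3)$ by
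\[ \omega_i+\sum_{\tau \in \mathcal{T}} \ell_{\tau}\, t_{\tau}\omega_{i+1}. \]
The map $u_i$ is a homomorphism, and we denote its image by $U_i$. Let $S$ be the family of all products $u_3(\ell_3)u_2(\ell_2)u_1(\ell_1)$, indexed by the triples $(\ell_1,\ell_2,\ell_3)$.

The next lemma is the almost orthogonality argument by which Ershov and Jaikin-Zapirain \cite{EJ}, building on Dymara and Januszkiewicz \cite{DJ}, established property (T) for elementary groups over non-commutative rings. We include the proof since we need the estimate for this particular family.

\begin{lemma}\label{lemma-expanding} The family $S$ is expanding on $(\Omega_{\net},\mu)$.
\end{lemma}
\begin{proof} Let $P_i$ be the orthogonal projection onto the $U_i$-invariant functions and let $Q_i=1-P_i$. Then $T=P_1P_2P_3$, and $\mathbb{E}$ is the projection onto the kernel of $L=Q_1+Q_2+Q_3$. Put $\varepsilon=p^{-1/2}<1/80$. We claim that, for $i \neq j$,
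\begin{equation}\label{equation-pairs}
\|P_iP_j-P_jP_i\| \leq 2\varepsilon \quad \text{and} \quad Q_iQ_j+Q_jQ_i \geq -\varepsilon(Q_i+Q_j).
\end{equation}

After a cyclic permutation of the coordinates, $U_i$ and $U_j$ consist of upper unitriangular matrices. So they generate a finite group in which commutators are central, and it suffices to check \eqref{equation-pairs} in each irreducible unitary representation of this group. There we have $ab=\beta(a,b)ba$ for $a \in U_i$ and $b \in U_j$, where $\beta$ is a scalar bicharacter. If $\beta$ is trivial, then $P_i$ and $P_j$ commute and \eqref{equation-pairs} is clear.

Otherwise, the elements $b$ for which $\beta(\cdot,b)$ is trivial form a subgroup of index at least $p$ in $U_j$. Any other $b$ sends $U_i$-invariant vectors to vectors on which $U_i$ acts by a non-trivial character, so that $P_ibP_i=0$. Averaging over $b$ gives $\|P_jP_i\|^2=\|P_iP_jP_i\| \leq \varepsilon^2$, which implies the first inequality. It also gives $\|P_i+P_j\| \leq 1+\|P_iP_j\| \leq 1+\varepsilon$. Hence $Q_i+Q_j \geq 1-\varepsilon$, and so $(Q_i+Q_j)^2 \geq (1-\varepsilon)(Q_i+Q_j)$. This is the second inequality.

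Summing over the three pairs, we get $L^2 \geq (1-2\varepsilon)L$. Thus $L \geq 1-2\varepsilon$ on the kernel of $\mathbb{E}$. Let $\xi$ be a unit vector in this kernel. Then $T\xi$ also lies in it, and by \eqref{equation-pairs},
\[ Q_1T\xi=0, \qquad \|Q_2T\xi\| \leq 2\varepsilon, \qquad \|Q_3T\xi\| \leq 4\varepsilon. \]
Therefore $(1-2\varepsilon)\|T\xi\|^2 \leq \langle LT\xi,T\xi \rangle \leq 20\varepsilon^2$, and $\|T\xi\| \leq 5\varepsilon \leq 1/16$.
\end{proof}

The family $S$ is also very redundant: any half of it detects as much as all of it.

\begin{lemma}\label{lemma-redundant} Let $\Delta \subseteq \Lambda$ and $\omega \in \Omega_{\net}$. If $s\omega$ vanishes on $\Delta$ for at least half of the $s \in S$, then $\omega$ vanishes on $\Delta^{(1)}$.
\end{lemma}
\begin{proof} For $\lambda \in \Delta$, each component of $(u_3(\ell_3)u_2(\ell_2)u_1(\ell_1)\omega)(\lambda)$ is a polynomial of degree at most $3$ in the entries of $\ell_1,\ell_2,\ell_3$. By the Schwartz--Zippel lemma, a non-zero polynomial of this degree vanishes on a proportion of at most $3/p<1/2$ of its arguments. Hence $s\omega$ vanishes on $\Delta$ for every $s \in S$. Taking $s$ to be the identity shows that $\omega$ vanishes on $\Delta$. Taking $s=u_i(\ell)$, with $\ell$ the basis vector of $\tau$, then shows that $\omega_{i+1}(\tau(\lambda))=0$ for all $\lambda \in \Delta$.
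\end{proof}

We now obtain the obstruction used in the main theorems. It is essential that the constant does not depend on $\Delta$.

\begin{proposition}\label{proposition-bound} Let $\net$ be a network and let $H$ be a finitely generated group. If $E_{\net}$ is weakly Borel reducible to $\cong_H$ or to $\cong_H^*$, then there is an integer $C$ such that, for every finite $\Delta \subseteq \Lambda$,
\[ |\Delta^{(n)}| \leq C\, v_H(Cn) \quad \text{for all sufficiently large } n. \]
\end{proposition}
\begin{proof} Apply Proposition \ref{proposition-uniform} to the weak reduction and the family $S$ to get $K'$, $m$, $r$ and $n_0$. Let $\Delta$ be finite. By (b), there is $n_1 \geq n_0$ such that any $\omega,\omega' \in K'$ with $\omega \approx_{n_1} \omega'$ agree on $\Delta$. We claim that, for all $n$ and all $\omega,\omega' \in K'$,
\[ \omega \approx_{n_1+rn} \omega' \quad \Longrightarrow \quad \omega \upharpoonright \Delta^{(n)}=\omega' \upharpoonright \Delta^{(n)}. \]
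This is true for $n=0$. If it is true for $n$ and $\omega \approx_{n_1+r(n+1)} \omega'$, then (c) shows that $s(\omega-\omega')$ vanishes on $\Delta^{(n)}$ for at least half of the $s \in S$. By Lemma \ref{lemma-redundant}, $\omega-\omega'$ vanishes on $\Delta^{(n+1)}$. This proves the claim.

Given $i<m$ and a pattern $w \in \{0,\dots,m-1\}^{B_{n_1+rn}}$, consider the set of $\omega \in K'$ such that $\iota(\omega)=i$ and $w$ extends to an element of $C(\omega)$. These sets cover $K'$ by (a). By the claim, each of them has measure at most $p^{-3|\Delta^{(n)}|}$. Since $\mu(K') \geq 1/2$,
\[ p^{3|\Delta^{(n)}|} \leq 2\, m^{1+v_H(n_1+rn)} \leq m^{3v_H(n_1+rn)}. \]
For $n \geq n_1$, this gives $|\Delta^{(n)}| \leq (\log m/\log p)\, v_H((r+1)n)$.
\end{proof}

\section{Representing a network by minimal subshifts}

Fix a finitely generated group $G$, possibly trivial, and a finite symmetric generating set $\Sigma$ containing $1$. We shall write the values of $\omega \in \Omega_{\net}$ on the sites of $G \times \Z^2$, for a suitable network $\net$. Minimality requires each value to be repeated on a syndetic set. For the linear action to be given by block codes, every copy of $\omega(\lambda)$ must have a copy of $\omega(\tau(\lambda))$ next to it. The difficulty is to meet both requirements with boundedly many values at each site.

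\subsection{The network}

Write each integer $h \geq 4$ as
\[ h=2^{k+1}+t, \qquad k=k(h) \geq 1, \qquad 0 \leq t<2^{k+1}. \]
Call $h$ \textit{early} if $t<2^k$ and \textit{late} otherwise. Let $\Lambda$ be the set of triples $(j,h,u)$ with $0 \leq j<k(h)$ and $u \in G$, where $u=1$ if $h$ is early and $|u| \leq 2^{k(h)-1}$ if $h$ is late. Let $\mathcal{T}$ consist of the following maps.
\begin{itemize}
\item[-] The map $\tau_{\uparrow}$ sends $(j,h,1)$ to $(j,h+1,1)$ and fixes the labels with $u \neq 1$.
\item[-] For $\sigma \in \Sigma$, the map $\tau_{\sigma}$ sends $(j,h,u)$ to $(j,h,u\sigma)$ if the latter is a label, and fixes it otherwise.
\end{itemize}
We denote this network by $\net(G)$. It consists of infinitely many rays, with larger and larger balls of $G$ attached along them.

\begin{lemma}\label{lemma-networkgrowth} For $J \geq 1$, let $\Delta_J=\{(j,2^{j+2},1): j<J\}$. Then
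\[ |\Delta_J^{(32n)}| \geq J\, n\, v_G(n) \quad \text{for all sufficiently large } n. \]
\end{lemma}
\begin{proof} Choose $k$ with $2^{k-2}<n \leq 2^{k-1}$ and assume that $k \geq J$. Every label $(j,h,u)$ with $j<J$ and $k(h)=k$ is reached from $\Delta_J$ in at most $h+|u| \leq 2^{k+3}<32n$ steps. Among these labels, $J\, 2^k\, v_G(2^{k-1})$ have $h$ late.
\end{proof}

\subsection{Placing the rays in the plane}

We use the H-tree layout familiar from circuit design. For $h=2^{k+1}+t$, define a non-empty clopen set $R_h \subseteq \Z_2^2$ by
\begin{align*}
R_h&=\{z: \val(z_2)=k,\ \ z_1 \equiv 2^{k+1} \pm (2^k-t) \bmod 2^{k+2}\} && \text{if $h$ is early,}\\
R_h&=\{z: \val(z_1)=k+1,\ \ z_2 \equiv 2^{k+1} \pm (2^{k+1}-t) \bmod 2^{k+2}\} && \text{if $h$ is late.}
\end{align*}
For $j<k(h)$, put $R_{j,h}=R_h+(2^j,2^j)$.

\begin{lemma}\label{lemma-htree} The sets $R_{j,h}$ have the following properties.
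\begin{itemize}
\item[a.] For every $z \in R_{j,h}$, there is $e \in \{-1,0,1\}^2$ with $z+e \in R_{j,h+1}$.
\item[b.] The sets with $h$ early are pairwise disjoint, and so are those with $h$ late.
\item[c.] The function $z \mapsto \{(j,h): z \in R_{j,h}\}$ is constant in a neighborhood of each point of $(\Z_2 \setminus \Z)^2$.
\end{itemize}
\end{lemma}
\begin{proof} It is enough to prove (a) for the sets $R_h$. If $h$ is early, move $z_1$ one step towards the class of $2^{k+1}$ modulo $2^{k+2}$. If $h$ is late, do the same with $z_2$. Only the two transitions need comment. When $t=2^k-1$, the new point satisfies $\val(z_1)=k+1$, and $\val(z_2)=k$ says that $z_2 \equiv 2^{k+1} \pm 2^k \bmod 2^{k+2}$. When $t=2^{k+1}-1$, the new point satisfies $\val(z_2)=k+1$, and $\val(z_1)=k+1$ says that $z_1 \equiv 2^{k+2} \pm 2^{k+1} \bmod 2^{k+3}$. In both cases it lies in $R_{h+1}$.

Let $z \in R_{j,h}$. If $h$ is early, then $j=\val(z_2)$ and $k=\val(z_2-2^j)$, because $j<k$. The class of $z_1-2^j$ modulo $2^{k+2}$ then determines $t$. If $h$ is late, then $j=\val(z_1)$ and $k+1=\val(z_1-2^j)$, and the class of $z_2-2^j$ determines $t$. This proves (b).

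Near a point of $(\Z_2 \setminus \Z)^2$, the quantities $\val(z_i)$ and $\val(z_i-2^{\val(z_i)})$ are finite and constant. By the previous paragraph, some neighborhood of the point meets only finitely many of the clopen sets $R_{j,h}$. This proves (c).
\end{proof}

\subsection{The subshifts}

For $k \geq 1$, let $\mathcal{Y}_k$ be the collection of sets $Y \subseteq G$ such that distinct points of $Y$ are at distance greater than $2^k$ and every point of $G$ is within distance $2^k$ of $Y$. It is a closed invariant subset of $\{0,1\}^G$, and it is non-empty since it contains every maximal set with the first property. Let $\mathcal{F}$ be a free $G$-subshift, given by Fact \ref{fact-free}, and fix an almost periodic point
\[ y=(c,Y_1,Y_2,\dots) \in \mathcal{F} \times \prod_{k \geq 1} \mathcal{Y}_k. \]
If $G$ is free abelian, then we can and do choose $y$ to be a Toeplitz point: use the supremum norm as the word length, let $Y_k=2^{k+1}G$, and let $c$ record a Toeplitz point of $P$ along each coordinate. Fix also $\zeta \in (\Z_2 \setminus \Z)^2$.

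Let $(j,h,u)$ be a label, with $h=2^{k+1}+t$. We say that the site $(g,n) \in G \times \Z^2$ \textit{carries} this label if $\zeta+n \in R_{j,h}$ and either
\begin{itemize}
\item[-] $h$ is early and the distance from $g$ to $Y_k$ is at most $2^k-t$, or
\item[-] $h$ is late and $g \in Y_ku$.
\end{itemize}
The \textit{neighbors} of $(g,n)$ are the sites $(g\sigma,n+e)$ with $\sigma \in \Sigma$ and $e \in \{-1,0,1\}^2$. In particular, each site is its own neighbor.

\begin{lemma}\label{lemma-carries} Every label is carried by some site. Each site carries at most one early and at most one late label. If a site carries $\lambda$ and $\tau \in \mathcal{T}$, then one of its neighbors carries $\tau(\lambda)$.
\end{lemma}
\begin{proof} The first statement holds because $\zeta+\Z^2$ is dense in $\Z_2^2$. The second follows from Lemma \ref{lemma-htree}(b) and the disjointness of the balls of radius $2^{k-1}$ around the points of $Y_k$.

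For the third, suppose that $(g,n)$ carries $\lambda=(j,h,u)$ and that $\tau(\lambda) \neq \lambda$. If $\tau=\tau_{\sigma}$, then $h$ is late and $(g\sigma,n)$ carries $\tau(\lambda)$. If $\tau=\tau_{\uparrow}$, then $u=1$. Choose $e$ with $\zeta+n+e \in R_{j,h+1}$. When $h$ is early, some $g\sigma$ is within distance $2^k-t-1$ of $Y_k$, and $(g\sigma,n+e)$ carries $(j,h+1,1)$. This includes the case $t=2^k-1$, in which $g\sigma \in Y_k$. When $h$ is late, $(g,n+e)$ carries $(j,h+1,1)$. Indeed, if $h+1$ is late, this holds because $g \in Y_k$. If $h+1=2^{k+2}$, it holds because $g$ is within distance $2^{k+1}$ of $Y_{k+1}$.
\end{proof}

We think of each site as having an early and a late \textit{slot}, each of which is empty or holds a label. For $\omega \in \Omega_{\net(G)}$, let $x_{\omega}$ be the configuration whose letter at $(g,n)$ consists of $c(g)$, the parities of $\val(\zeta_1+n_1)$ and $\val(\zeta_2+n_2)$, and a record for each slot. The record of an empty slot is a blank. The record of a slot holding $\lambda=(j,h,u)$ has three parts:
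\begin{itemize}
\item[-] the \textit{value} $\omega(\lambda) \in \F^3$;
\item[-] a \textit{mark}, which tells whether $u=1$;
\item[-] for each $\tau \in \mathcal{T}$, a \textit{pointer} in $\Sigma \times \{-1,0,1\}^2 \times \{\text{early},\text{late}\}$ to a neighboring slot holding $\tau(\lambda)$. We take the first such pointer in a fixed ordering.
\end{itemize}
The labels themselves are not recorded, so the alphabet is finite. Only the values depend on $\omega$. Let $X_{\omega}$ be the orbit closure of $x_{\omega}$. Since $\omega \mapsto x_{\omega}$ is continuous, $\omega \mapsto X_{\omega}$ is Borel.

\begin{theorem}\label{theorem-representation} The subshifts $X_{\omega}$ have the following properties.
\begin{itemize}
\item[a.] Each $X_{\omega}$ is a free minimal $(G \times \Z^2)$-subshift. It is Toeplitz if $G$ is free abelian.
\item[b.] The map $\omega \mapsto X_{\omega}$ is injective.
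\item[c.] If $\omega \mathbin{E_{\net(G)}} \omega'$, then $(X_{\omega},x_{\omega})$ and $(X_{\omega'},x_{\omega'})$ are conjugate.
\end{itemize}
\end{theorem}
\begin{proof} (a) Let $F$ be a finite set of sites and let $F'$ be the set of their neighbors. By Lemma \ref{lemma-htree}(c), there is $N$ such that, for $(g,n) \in F'$, adding an element of $2^N\Z^2$ to $n$ changes neither the two parities nor the set of pairs $(j,h)$ with $\zeta+n \in R_{j,h}$. Only finitely many such pairs occur. So the labels carried on $F'$, and the letters of $c$ seen there, depend on finitely many coordinates of $y$. Let $A$ be the set of $a \in G$ such that $a^{-1} \cdot y$ agrees with $y$ on these coordinates. Then
\[ x_{\omega}(ag,b+n)=x_{\omega}(g,n) \quad \text{for all } (g,n) \in F \text{ and } (a,b) \in A \times 2^N\Z^2. \]
The set $A$ is syndetic, and it contains a subgroup of finite index if $y$ is Toeplitz. Hence $x_{\omega}$ is almost periodic, and it is Toeplitz when $G$ is free abelian.

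In any point of $X_{\omega}$, the first component depends only on $g$ and is an element of $\mathcal{F}$. The $i$-th parity component depends only on $n_i$ and is an element of $P$. As $\mathcal{F}$ and $P$ are free, so is $X_{\omega}$.

(b) Suppose that $X_{\omega}=X_{\omega'}$. Choose $(a_i,b_i) \in G \times \Z^2$ such that
\[ x_{\omega}(a_ig,b_i+n) \longrightarrow x_{\omega'}(g,n) \quad \text{for every site } (g,n). \]
We may assume that $b_i$ converges in $\Z_2^2$. The configurations $x_{\omega}$ and $x_{\omega'}$ have the same parity components, so the limit is $0$ by Lemma \ref{lemma-parity}.

Let $\lambda=(j,h,u)$ be a label, carried by $(g,n)$, and let $i$ be large. Then the corresponding slot of $(a_ig,b_i+n)$ is not empty. Also $\zeta+b_i+n \in R_{j,h}$, so this slot holds a label of the form $(j,h,u')$. If $h$ is early, then $u'=u=1$. If $h$ is late, then the late slot of $(gu^{-1},n)$ holds $(j,h,1)$. By convergence of the marks, so does the late slot of $(a_igu^{-1},b_i+n)$. Hence $a_ig \in Y_ku$, and again $u'=u$. Comparing values gives $\omega(\lambda)=\omega'(\lambda)$. Thus $\omega=\omega'$.

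(c) Let $\omega'=\gamma\omega$ with $\gamma \in GL_3(\mathcal{R})$. The entries of $\gamma$ are non-commutative polynomials in the operators $t_{\tau}$, say of degree at most $\rho$. Therefore $\omega'(\lambda)$ is a linear function, independent of $\lambda$, of the vectors $\omega(\tau_1 \cdots \tau_q(\lambda))$ with $q \leq \rho$. Starting from any slot which holds $\lambda$, we can read these vectors in $x_{\omega}$ by following at most $\rho$ pointers. Hence some block code sends $x_{\omega}$ to $x_{\omega'}$. Applying this to $\gamma^{-1}$ gives a block code in the opposite direction. The two codes are mutually inverse on the orbits of these points, and hence on their closures.
\end{proof}

The papers \cite{GJS,ST} work with the alphabet $\{0,1\}$. To pass to this alphabet, number our letters $1,\dots,M-1$ and replace the letter $i$ by the word $110^i10^{M-i}$, written along the last coordinate. The occurrences of $11$ locate these words. So the substitution can be undone locally, and all three parts of Theorem \ref{theorem-representation} remain true.

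\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{theorem-growth}] By Theorem \ref{theorem-representation}, the maps $\omega \mapsto X_{\omega}$ and $\omega \mapsto (X_{\omega},x_{\omega})$ are weak Borel reductions from $E_{\net(G)}$ to unpointed and pointed conjugacy of free minimal $(G \times \Z^2)$-subshifts. So the hypothesis implies that $E_{\net(G)}$ is weakly Borel reducible to $\cong_H$ or to $\cong_H^*$. Let $C$ be given by Proposition \ref{proposition-bound}. By Lemma \ref{lemma-networkgrowth}, for every $J$ and all sufficiently large $n$,
\[ J\, n\, v_G(n) \leq |\Delta_J^{(32n)}| \leq C\, v_H(32Cn). \]
Since $C$ does not depend on $J$, the conclusion holds with the constant $32C$.
\end{proof}

When $G$ is free abelian, this proof uses the hypothesis only on free Toeplitz subshifts.

\begin{proof}[Proof of Theorem \ref{theorem-dimension}] Take $G=\Z^{d-1}$ and $H=\Z^d$. For each $C$, the ratio $v_H(Cn)/(n\,v_G(n))$ is bounded. Hence neither pointed nor unpointed conjugacy of free Toeplitz $\Z^{d+1}$-subshifts is Borel reducible to $\cong_{\Z^d}$ or to $\cong^*_{\Z^d}$.

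For the reductions in the other direction, send a minimal $\Z^d$-subshift $X$ to the product $X \times P$, regarded as the $\Z^{d+1}$-subshift of configurations $(n,n') \mapsto (x(n),e(n'))$ with $x \in X$ and $e \in P$. This subshift is minimal, and it is free and Toeplitz whenever $X$ is. A conjugacy from $X$ to $X'$ induces one from $X \times P$ to $X' \times P$. Conversely, the minimal subsets of $X \times P$ for the subgroup $\Z^d$ are the sets $X \times \{e\}$. So a conjugacy from $X \times P$ to $X' \times P$ restricts to a conjugacy from each $X \times \{e\}$ to some $X' \times \{e'\}$. Thus $X \mapsto X \times P$ is a Borel reduction. For a fixed $e \in P$, so is $(X,x) \mapsto (X \times P,(x,e))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-treeable}] The reductions just constructed are injective, so it suffices to treat $d=2$. Let $G$ be trivial. Then $\net(G)$ is a union of infinitely many disjoint rays, and $\mathcal{R}=\F[t]$, where $t$ acts as the one-sided shift on each ray. The group $\Gamma=SL_3(\F[t])$ is a lattice in $SL_3(\F((t^{-1})))$ and hence has property (T); see \cite{BHV}.

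The action of $\Gamma$ on $\Omega_{\net(G)}$ is ergodic, since every non-trivial character has an infinite orbit. It is also essentially free. Indeed, on the factor belonging to one ray, the fixed points of an element $\gamma \neq 1$ form a proper closed subgroup, which has measure at most $1/2$, and there are infinitely many independent factors. By Fact \ref{fact-kazhdan}, the orbit equivalence relation is not treeable. By Theorem \ref{theorem-representation}, it is Borel isomorphic to a subrelation of conjugacy on a Borel set of free Toeplitz $\Z^2$-subshifts, and likewise in the pointed case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-antichain}] Choose pairwise disjoint intervals $I_k \subseteq [0,\infty)$ of length $40k$, for $k \geq 1$, and let $a_k$ be their midpoints. For a set $A$ of positive integers, put
\[ \psi_A(a)=\sum_{k \in A} \max\Big(0,\,k-\frac{|a-a_k|}{20}\Big), \qquad \log g_A(R)=R^{0.85}\,e^{\psi_A(\log R)}. \]
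The function $\psi_A$ is $(1/20)$-Lipschitz. Thus, for all $b \geq 1$,
\begin{equation}\label{equation-slopes}
b^{0.8}\log g_A(R) \leq \log g_A(bR) \leq b^{0.9}\log g_A(R).
\end{equation}
Since $2^{0.9}<2<\eta^{0.8}$, Fact \ref{fact-growth} gives a finitely generated group $G_A$ with growth equivalent to $g_A$. The group $H_A=G_A \times \Z^2$ has subexponential growth and is therefore amenable.

Suppose that $A \setminus A'$ is infinite, and that one of the conjugacy relations under consideration for $H_A$ is Borel reducible to one for $H_{A'}$. Theorem \ref{theorem-growth} gives $v_{G_A}(n) \leq v_{H_{A'}}(Cn)$ for some $C$ and all large $n$. Taking logarithms and using \eqref{equation-slopes}, we find $C'$ such that
\[ \log g_A(R) \leq C' \log g_{A'}(R) \quad \text{for all large } R. \]
But for $k \in A \setminus A'$ and $R=e^{a_k}$, the ratio of these two logarithms is $e^k$, a contradiction. It remains to let $A$ range over an almost disjoint family of continuum many infinite sets.
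\end{proof}

\section{Minimal subshifts in dimension one}

For unpointed $\Z$-subshifts, Proposition \ref{proposition-uniform} can be applied without any linear structure. The reason is that two independent samples of a random subshift share a long word with a probability which is not exponentially small. We write $L_N(X)$ for the set of words of length $N$ which occur in $X$, and $h(X)=\inf_N \frac{1}{N}\log|L_N(X)|$ for the entropy of $X$.

\begin{lemma}\label{lemma-commonword} Let $\omega \mapsto X(\omega)$ be a Borel family of $\Z$-subshifts, defined on a Borel set $K$ of positive measure, and let $\varepsilon>0$. Then there is $\alpha>0$ such that, for infinitely many $N$, some word $w$ satisfies
\[ \mu\{\omega \in K: w \in L_N(X(\omega))\} \geq \alpha\, e^{-\varepsilon N}. \]
\end{lemma}
\begin{proof} For each $\omega$ there is $k$ with $\frac{1}{k}\log|L_k(X(\omega))| \leq h(X(\omega))+\varepsilon$. There are countably many possibilities for $k$ and $L_k(X(\omega))$. So we can fix $k$, a finite set of words $L$, and a Borel set $Z \subseteq K$ of measure $\alpha>0$ on which this inequality holds and $L_k(X(\omega))=L$.

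Let $N$ be a multiple of $k$. For $\omega \in Z$, the set $L_N(X(\omega))$ is contained in the set $L^{N/k}$ of concatenations of $N/k$ words from $L$, and
\[ |L_N(X(\omega))| \geq e^{Nh(X(\omega))} \geq e^{-\varepsilon N}|L^{N/k}|. \]
Averaging over $w \in L^{N/k}$ gives the required word.
\end{proof}

Recall that a probability measure preserving action has \textit{spectral gap} if there are no almost invariant unit vectors among the square integrable functions of mean zero.

\begin{proof}[Proof of Theorem \ref{theorem-onedimension}] Give $\Omega$ a compact metric which generates its Borel sets. By spectral gap, there is a finite symmetric subset of $\Gamma$ containing $1$ whose averaging operator has norm less than $1$ on the mean zero functions on $\Omega \times \Omega$. Let $S$ be the family of all products of a fixed large number of its elements, so that the corresponding operator $T$ has norm at most $1/16$ there. In particular, $S$ is expanding on $\Omega$.

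Assume that $f$ is a weak Borel reduction to $\cong_{\Z}$, and let $K'$, $r$ and $n_0$ be given by Proposition \ref{proposition-uniform}. Put
\[ W_n=\{(\omega,\omega') \in K' \times K': \omega \approx_n \omega'\}, \qquad \pi_n=(\mu \times \mu)(W_n). \]
By (b), the Borel sets $W_n$ decrease to a subset of the diagonal. Since $\mu$ has no atoms, $\pi_n \rightarrow 0$. By (c), we have $T1_{W_n} \geq 1/2$ on $W_{n+r}$ for $n \geq n_0$. As soon as $\pi_n \leq 1/4$ also holds, Chebyshev's inequality gives
\[ \pi_{n+r} \leq 16\,\|T1_{W_n}-\pi_n\|^2 \leq \pi_n/16. \]
Hence there is $\kappa>0$ such that $\pi_n \leq e^{-\kappa n}$ for all large $n$.

On the other hand, apply Lemma \ref{lemma-commonword} to $f$, with $\varepsilon<\kappa/4$, on a positive measure subset of $K'$ on which $\iota$ is constant. If $\omega$ and $\omega'$ belong to this subset and their subshifts share a word of length $N$, then $\omega \approx_n \omega'$ for $n=\lfloor (N-1)/2 \rfloor$, by shift invariance. Therefore $\pi_n \geq \alpha^2e^{-2\varepsilon N}$ for infinitely many $N$. This contradicts the upper bound.
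\end{proof}

\section{Concluding Remarks}

Theorems \ref{theorem-dimension} and \ref{theorem-treeable} place $\cong_{\Z^d}$ and $\cong^*_{\Z^d}$ strictly between the hyperfinite relations and the universal countable Borel equivalence relation for every $d \geq 2$. For $d=1$ they give only the strict upper bound. The construction of Section 5 uses two directions to keep infinitely many paths from accumulating at one site, and we do not know how to imitate it on a line. On the other hand, Theorem \ref{theorem-onedimension} says nothing about profinite actions, whose squares are not ergodic. The following part of the questions of Gao and Kaya therefore remains.

\begin{question} Are $\cong_{\Z}$ and $\cong^*_{\Z}$ hyperfinite? In particular, can a free profinite action of a non-abelian free group be weakly Borel reduced to one of them?
\end{question}

The factor $\Z^2$ in Theorem \ref{theorem-growth} serves only to hold the sets $R_{j,h}$. It would be interesting to know whether it can be removed.

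\begin{question} Let $G$ and $H$ be infinite finitely generated groups with ${\cong_G} \leq_B {\cong_H}$. Is there a constant $C$ such that $v_G(n) \leq v_H(Cn)$ for all $n \geq 1$? Do $\Z^4$ and the integer Heisenberg group, which have the same growth, have Borel bireducible conjugacy relations?
\end{question}

\end{document}
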